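\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\E}{\mathrm e}
\newcommand{\bS}{\partial_\infty\widetilde S}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Hitchin characters and totally nonnegative geodesic currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A geodesic current on a closed surface $S$ defines a family of determinants, its minors. We prove that these are all nonnegative if and only if the current comes from a Hitchin homomorphism $\pi_1(S)\to\PSL_n(\R)$ for some $n$. No rank, regularity or strictness is assumed, so finite dimensionality is a consequence of positivity. The Hitchin components of all ranks are thus the connected components of one space, defined by inequalities alone. A sharp quantitative version specifies up to which order the minors must be tested. We also classify the totally nonnegative functions on a circularly ordered surface group, and determine which other sign patterns the minors can have.
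\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Background and motivation}
Let $S$ be a closed oriented surface of genus at least $2$, with fundamental group $\Gamma$ and circle at infinity $\bS$. The \emph{Hitchin component} $\Hit_n(S)$ is the component of the $\PSL_n(\R)$--character variety of $\Gamma$ that contains the holonomies of hyperbolic metrics, composed with the irreducible representation $\PSL_2(\R)\to\PSL_n(\R)$ \cite{Hit}. We let $\Hit_1(S)$ be a point.

Bonahon and Dreyer \cite{BD}, building on \cite{Lab1, FG}, identify $\Hit_n(S)$ with a polyhedral cone. Their description depends on the integer $n$ and on the choice of a geodesic lamination. Geodesic currents provide a setting that depends on neither. Each Hitchin character $\rho$ has a geodesic current $\mu_\rho$ \cite{Lab2, MZ, BCLS}, so that the Hitchin components of all ranks map to one cone $\CC(S)$. This article determines the union of their images.

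For a given $n$, the image is known to be described by equations. Bonahon \cite{Bon} found the equation for $n=2$. Labourie \cite{Lab2} proved that $\Hit_n(S)$ corresponds to the H\"older cross ratios for which certain determinants of one order never vanish, while those of the next order vanish identically. The second condition puts the linear representation into the hypotheses, since it says that a certain kernel has rank $n$.

We show that no equation is needed. It suffices to ask that the determinants be nonnegative. This has no counterpart in the classical theory of total positivity, where the translation invariant kernels on $\mathbb Z$ or $\R$ depend on infinitely many parameters and usually have infinite rank \cite{AESW, Kar}.

\subsection{Main results}
A \emph{geodesic current} is a $\Gamma$--invariant positive Radon measure on the space $G(\widetilde S)$ of ordered pairs of distinct points of $\bS$. As in \cite{BD}, it need not be invariant under the exchange of the two points. The space $\CC(S)$ of geodesic currents carries the weak$^*$ topology.

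A \emph{separated pair of order $k$} consists of two tuples $X=(x_1,\dots,x_k)$ and $Y=(y_1,\dots,y_k)$ such that $x_1$, \dots, $x_k$, $y_1$, \dots, $y_k$ are distinct and occur counterclockwise in this order on $\bS$. The corresponding \emph{minor} of $\mu\in\CC(S)$ is
$$
\Delta^\mu(X;Y)=\det\Bigl(\exp\mu\bigl([x_1,x_i)\times[y_1,y_j)\bigr)\Bigr)_{1\leq i,j\leq k},
$$
where arcs are counterclockwise and $[x,x)=\varnothing$. We call $\mu$ \emph{$p$--nonnegative} if its minors of order at most $p$ are nonnegative, and \emph{totally nonnegative} if this holds for all $p$. Every geodesic current is $2$--nonnegative.

\begin{thm}[Characterization of the Hitchin components]
\label{thm:Main}
A geodesic current is totally nonnegative if and only if it is equal to $\mu_\rho$ for some $n\geq1$ and some $\rho\in\Hit_n(S)$. The rule $\rho\mapsto\mu_\rho$ is a homeomorphism from the disjoint union $\bigsqcup_{n\geq1}\Hit_n(S)$ to the space of totally nonnegative geodesic currents.
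\end{thm}

In particular, no current has positive minors of every order. In this sense there is no Hitchin component with $n=\infty$.

For a given current, only finitely many orders matter. Choose a hyperbolic metric $m$ on $S$, so that $\Gamma\subset\PSL_2(\R)$ and $\bS=\R\cup\{\infty\}$, and let $L_m=dx\,dy/(y-x)^2$ be its Liouville current. Averaging $\mu$ for the invariant probability measure of $\Gamma\backslash\PSL_2(\R)$ gives a $\PSL_2(\R)$--invariant Radon measure. There is therefore a number $s_m(\mu)$ such that
\begin{equation}
\label{eq:Average}
\int_{\Gamma\backslash\PSL_2(\R)}\mu(gB)\,dg=s_m(\mu)\,L_m(B)
\end{equation}
for every Borel set $B\subset G(\widetilde S)$. This is the $m$--length of $\mu$, normalized so that $s_m(L_m)=1$. It depends continuously on $\mu$.

\begin{thm}[Finite Order Criterion]
\label{thm:Finite}
If $\mu\in\CC(S)$ is $p$--nonnegative for some $p>s_m(\mu)+2$, then $\mu=\mu_\rho$ for some $\rho\in\Hit_n(S)$ with $n\leq s_m(\mu)+1$.
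\end{thm}

The threshold is sharp. If $s>0$ is not an integer, $sL_m$ is $p$--nonnegative for every $p<s+2$ and is not a Hitchin current; see \S\ref{subsect:Powers}.

Theorem~\ref{thm:Main} has a version that involves only the group $\Gamma$. Pick a point $o\in\bS$ with trivial stabilizer, and order $\Gamma$ circularly by identifying it with the orbit $\Gamma o$. Say that a function $f\colon\Gamma-\{1\}\to(0,\infty)$ is \emph{totally nonnegative} if $\det\bigl(f(\alpha_i^{-1}\beta_j)\bigr)\geq0$ whenever $\alpha_1$, \dots, $\alpha_k$, $\beta_1$, \dots, $\beta_k$ are distinct and circularly ordered. Let $\F_\rho$ denote the flag curve of $\rho$, recalled in \S\ref{subsect:Flag}.

\begin{thm}[Totally nonnegative functions]
\label{thm:Functions}
The totally nonnegative functions on $\Gamma$ are exactly the functions
$$
f(\gamma)=\E^{\theta(\gamma)}\bigl|\phi\bigl(\rho(\gamma)v\bigr)\bigr|,
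$$
where $\theta\colon\Gamma\to\R$ is a homomorphism, $\rho\colon\Gamma\to\PSL_n(\R)$ is a Hitchin homomorphism for some $n\geq 1$, the vector $v$ spans $\F_\rho(o)^{(1)}$, and the linear form $\phi$ has kernel $\F_\rho(o)^{(n-1)}$.
\end{thm}

One may also prescribe other signs for the minors, whose definition makes sense for the opposite of a current. Of the $2^{p-1}$ conceivable sign patterns up to order $p$, only $p$ occur.

\begin{thm}[Sign patterns]
\label{thm:Signs}
Let $\mu$ be a geodesic current without atoms, or the opposite of one. Suppose that no minor of order at most $p$ vanishes. Then there is an $s\in\R-\mathbb Z$ such that these minors have the same signs as those of $sL_m$.
\end{thm}

All four statements rest on the estimate of \S\ref{sect:Rank}. Suppose that the $k$ points of $Y$ are consecutive in a grid of mesh $1/N$. Then, on average, a minor of order $k$ is at most a constant times $N^{-k(k-1)/2}$, because it factors into increments of monotone functions. On the other hand, invariance under $\Gamma$ and nonnegativity in order $k+1$ give a lower bound whose exponent is only linear in $k$. The two bounds conflict for large $k$.

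Several earlier works are close to ours. For multiples of $L_m$, Theorem~\ref{thm:Finite} reduces to the classical determination of the totally nonnegative powers of $y-x$; see \cite{Kar}, and \cite{BGKP} for its history and its relation to Wallach sets. For currents already known to be Hitchin, the bound $n\leq s_m(\mu)+1$ follows from the work of Potrie and Sambarino \cite{PS}; see also Costantini and Martin-Baillon \cite{CM}. The idea that monotonicity controls each eigenvalue gap is present in \cite{PS}, and our estimate can be seen as a discrete form of it that needs no representation. Beyrer and Pozzetti \cite{BP} study a partial positivity condition for finite dimensional representations, and Reid \cite{Rei} a tropical form of Labourie's rank condition.

Theorem~\ref{thm:Main} complements the parametrization of \cite{BD} and does not subsume it, and we do not know of a published conjecture that it settles. Once the rank is shown to be finite, we follow the strategy of \cite{Lab2} and conclude with a theorem of Guichard \cite{Gui}. We leave open the description of the currents of infinite rank that realize the sign patterns of Theorem~\ref{thm:Signs}.

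\section{Minors of geodesic currents}
\label{sect:Minors}

In this section $\mu$ is a geodesic current or the opposite of one.

\subsection{Kernels}
A \emph{kernel} for $\mu$ is a positive function $K$, defined on some set of pairs $(x,y)$, such that
\begin{equation}
\label{eq:Kernel}
\frac{K(x,y)K(x',y')}{K(x,y')K(x',y)}=\exp\mu\bigl([x,x')\times[y,y')\bigr)
\end{equation}
whenever the box $[x,x']\times[y,y']$ is in its domain. There is a kernel on each product $[a,b]\times[c,d]$ of disjoint arcs, namely $\exp\mu\bigl([a,x)\times[c,y)\bigr)$. Write $K(X;Y)=\det\bigl(K(x_i,y_j)\bigr)$. Rescaling rows and columns gives
\begin{equation}
\label{eq:Gauge}
K(X;Y)=\Delta^\mu(X;Y)\prod_{i=1}^k\frac{K(x_i,y_1)K(x_1,y_i)}{K(x_1,y_1)}.
\end{equation}
The signs of the minors can therefore be computed with any kernel. Minors of order $0$ are equal to $1$ by convention.

\begin{lem}
\label{lem:Pencils}
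Let $x\in\bS$. On the set of pairs with first coordinate $x$, the measure $\mu$ is zero or a single atom. The same holds for the second coordinate.
\end{lem}

\begin{proof}
This is well known, and we recall the argument. The stabilizer of $x$ is trivial, or is cyclic and fixes one other point $x^*$. Let $J$ be a compact arc avoiding $x$, and avoiding $x^*$ if it exists. By cocompactness, there are distinct $\gamma_i\in\Gamma$ such that $\gamma_i^{-1}$ sends a base point of $\widetilde S$ to within bounded distance of a fixed ray ending at $x$. The sets $\gamma_i(\{x\}\times J)$ then stay in a compact subset of $G(\widetilde S)$. Each meets only finitely many of the others, since only finitely many translates of $J$ under the stabilizer of $x$ meet $J$. Infinitely many of them are consequently pairwise disjoint, which forces $\mu(\{x\}\times J)=0$.
\end{proof}

If $\mu$ has no atoms, it follows that the mass of a box, and hence every minor, depends continuously on the points involved. The separated pairs of order $k$ form a connected space. If no minor of order $k$ vanishes, these minors therefore have a common sign $\epsilon_k=\pm1$. Note that $\epsilon_0=\epsilon_1=1$.

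\subsection{The exchange inequality}
We will use the Desnanot--Jacobi identity
\begin{equation}
\label{eq:Jacobi}
\det M\,\det M^{a,b}_{c,d}=\det M^a_c\,\det M^b_d-\det M^a_d\,\det M^b_c
\end{equation}
for a square matrix $M$ and indices $a<b$, $c<d$. Here superscripts indicate deleted rows, and subscripts deleted columns.

\begin{lem}[Exchange Inequality]
\label{lem:Exchange}
Let $X$, $X'$, $Y$, $Y'$ be $k$--tuples whose concatenations $(XX';YY')$ form a separated pair. Let $K$ be a kernel on a product of arcs containing this pair, and set
$$
\delta=K(X;Y)K(X';Y')-K(X;Y')K(X';Y).
$$
\begin{enumerate}
\item If $\mu$ has no atoms and no minor of order at most $k+1$ vanishes, then $\epsilon_{k-1}\epsilon_{k+1}\delta>0$.
\item If $\mu$ is $(k+1)$--nonnegative, then $\delta\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be the $2k\times2k$ matrix of values of $K$. For $0\leq a,b\leq k$, let $d_{ab}$ be its minor on the rows $a+1$, \dots, $a+k$ and the columns $b+1$, \dots, $b+k$. By \eqref{eq:Jacobi}, the difference $d_{ab}d_{a+1,b+1}-d_{a,b+1}d_{a+1,b}$ is the product of a minor of order $k+1$ and a minor of order $k-1$. In case~(1), the conclusion follows from the identity
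$$
\frac{d_{00}d_{kk}}{d_{0k}d_{k0}}=\prod_{0\leq a,b<k}\frac{d_{ab}\,d_{a+1,b+1}}{d_{a,b+1}\,d_{a+1,b}}.
$$

The same argument proves (2) if all $d_{ab}$ are positive, and (2) is trivial if $M$ has rank less than $k$. In the remaining case we use Whitney's smoothing. For $0<t<1$, all minors of the matrix $T=(t^{(i-j)^2})$ are positive \cite{Kar}. By the Cauchy--Binet formula, the minors of $TMT$ of order $k\pm1$ are nonnegative and those of order $k$ are positive. The inequality thus holds for $TMT$, which tends to $M$ as $t\to0$.
\end{proof}

\subsection{Multiples of the Liouville current}
\label{subsect:Powers}
The function $(y-x)^s$, for $x<y$ in $\R$, is a kernel for $sL_m$. The following computation is classical.

\begin{lem}
\label{lem:Powers}
If $s\in\R-\mathbb Z$, no minor of $sL_m$ vanishes, and $\epsilon_{k-1}\epsilon_{k+1}$ is the sign of $s-k+1$ for every $k\geq1$.
\end{lem}

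\begin{proof}
A nontrivial combination of $(y-x_1)^s$, \dots, $(y-x_k)^s$ has at most $k-1$ zeros $y>x_k$. Indeed, divide it by $(y-x_1)^s$ and differentiate with respect to the variable $-1/(y-x_1)$. This gives a combination of the same form with $k-1$ terms and exponent $s-1$, and the claim follows from Rolle's theorem by induction. Hence no minor vanishes.

To find the signs, let the points of $X$ and those of $Y$ coalesce. After division by positive Vandermonde factors, the minor of order $k$ tends to
$$
W_k=\det\bigl(\partial_x^a\partial_y^b(y-x)^s\bigr)_{0\leq a,b<k}=c_k(y-x)^{k(s-k+1)}.
$$
By \eqref{eq:Jacobi}, $W_{k+1}W_{k-1}=W_k\,\partial_x\partial_yW_k-\partial_xW_k\,\partial_yW_k$. This gives $c_{k+1}c_{k-1}=k(s-k+1)c_k^2$, with $c_0=c_1=1$.
\end{proof}

\section{The geodesic current of a Hitchin character}

\subsection{The flag curve}
\label{subsect:Flag}
We will use two results from the theory of Hitchin homomorphisms. Let $n\geq2$.

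\begin{thm}[Labourie \cite{Lab1}]
\label{thm:Labourie}
A Hitchin homomorphism $\rho\colon\Gamma\to\PSL_n(\R)$ has a continuous equivariant map $\F_\rho$ from $\bS$ to the space of complete flags of $\R^n$, depending continuously on $\rho$, with the following properties.
\begin{enumerate}
\item For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ are real with distinct moduli, and $\F_\rho$ sends the attracting point of $\gamma$ to the attracting flag of $\rho(\gamma)$.
\item For distinct points $x_i$ and integers $n_i\geq0$ with sum $n$, the space $\R^n$ is the direct sum of the $\F_\rho(x_i)^{(n_i)}$.
\end{enumerate}
\end{thm}

The contragredient of $\rho$ is conjugate to a Hitchin homomorphism, so (2) also holds for the dual flags.

\begin{thm}[Guichard \cite{Gui}]
\label{thm:Guichard}
Let $\rho\colon\Gamma\to\PSL_n(\R)$ admit a continuous equivariant map $\bS\to\mathbb P(\R^n)$ that sends any $n$ distinct points to independent lines. Then $\rho$ is conjugate under $\PGL_n(\R)$ to a Hitchin homomorphism.
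\end{thm}

\subsection{Total nonnegativity}
For $x$, $y\in\bS$, let $\xi(y)$ be a vector spanning $\F_\rho(y)^{(1)}$, and let $\eta(x)$ be a linear form with kernel $\F_\rho(x)^{(n-1)}$. The next statement is one form of the positivity of the flag curve \cite{FG}. We include a proof.

\begin{prop}
\label{prop:HitchinTN}
Let $(X;Y)$ be a separated pair of order $k\leq n$. The $\eta(x_i)$ and $\xi(y_j)$ can be chosen so that all minors of the matrix $\bigl(\langle\eta(x_i),\xi(y_j)\rangle\bigr)$ are positive.
\end{prop}

\begin{proof}
Choose $q\in(x_k,y_1)$ and $q'\in(y_k,x_1)$, and a basis $e_a\in\F_\rho(q)^{(a)}\cap\F_\rho(q')^{(n-a+1)}$ of $\R^n$. Let $P$ and $Q$ be the $n\times k$ matrices whose columns are the coordinates of the $\eta(x_i)$ and of the $\xi(y_j)$. By Theorem~\ref{thm:Labourie}(2) and its dual, their minors on consecutive rows and consecutive columns are nonzero. Choose the signs of the $e_a$ so that the first column of $Q$ is positive. Then choose the signs of the $\eta(x_i)$ and of the other $\xi(y_j)$ so that the first rows of $P$ and $Q$ are positive.

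The signs of the above minors now depend only on $\rho$, and are locally constant. The set of Hitchin homomorphisms is connected, so we may compute them when $\rho$ comes from a hyperbolic metric, with $q=0$ and $q'=\infty$. Up to positive factors on rows and columns, we then have $Q=(y_j^{a-1})$ and $P=\bigl((-1/x_i)^{a-1}\bigr)$. These are Vandermonde matrices on increasing positive numbers, so the signs are positive.

By Fekete's criterion \cite{Kar}, a matrix whose minors on consecutive rows and columns are positive has all its minors positive. The Cauchy--Binet formula applied to $P^{\mathrm t}Q$ completes the proof.
\end{proof}

By the case $k=2$, the logarithm of the left hand side of \eqref{eq:Kernel}, for $K(x,y)=|\langle\eta(x),\xi(y)\rangle|$, is a positive function of the box. It is also continuous, additive, $\Gamma$--invariant and independent of the choice of $\eta$ and $\xi$. It therefore defines a geodesic current $\mu_\rho$ without atoms, which depends continuously on $\rho$. For $n=1$ we set $\mu_\rho=0$.

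The minors of $\mu_\rho$ are positive in orders at most $n$, by Proposition~\ref{prop:HitchinTN}. They vanish in higher orders, because $|\langle\eta,\xi\rangle|$ has rank $n$ on each product of disjoint arcs. In particular $\mu_\rho$ is totally nonnegative, and it determines $n$.

\section{Strictness and continuity}

We now begin the proof of the converse. Invariance under $\Gamma$ first allows us to strengthen the weak inequalities.

\begin{prop}
\label{prop:Strict}
If $\mu\in\CC(S)$ is $(k+1)$--nonnegative and has a nonzero minor of order $k$, all its minors of order at most $k$ are positive.
\end{prop}

\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Let $\Delta^\mu(P;Q)>0$ have order $k\geq2$. Expanding this determinant provides a nonzero minor of order $k-1$. All minors of order less than $k$ are therefore positive.

\smallskip
\noindent\textsc{Step 1.} For any two disjoint open arcs $I$ and $J$, there is a positive minor of order $k$ with $X\subset I$ and $Y\subset J$.

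Any proper closed arc can be sent into any open arc by an element of $\Gamma$. Choose $\alpha\in\Gamma$ sending into $I$ the arc that runs through $Q$ and then $P$. Choose $\beta\in\Gamma$ sending into $J$ the arc that runs through $P$ and then $Q$. The tuples $\alpha P$, $\beta P$, $\beta Q$, $\alpha Q$ occur in this order, so Lemma~\ref{lem:Exchange}(2) gives
$$
K(\alpha P;\beta Q)\,K(\beta P;\alpha Q)\geq K(\alpha P;\alpha Q)\,K(\beta P;\beta Q)>0.
$$
We can thus take $(X;Y)=(\alpha P;\beta Q)$.

\smallskip
\noindent\textsc{Step 2.} If $K(X;Y)=0$ has order $k$, then $K(X';Y')=0$ for all $k$--tuples $X'\subset[x_1,x_k]$ and $Y'\subset[y_1,y_k]$.

Let $v(y)=\bigl(K(x_i,y)\bigr)_i\in\R^k$ and $v_j=v(y_j)$. Since the minors of order $k-1$ are positive, any $k-1$ of the $v_j$ are independent, and span the same hyperplane $H$. By Cramer's rule, the linear relation between the $v_j$ has nonzero coefficients of alternating signs. Hence $v_{j+1}$ is equal to $\lambda v_j$, with $\lambda>0$, modulo the other $k-2$ vectors. For $y\in(y_j,y_{j+1})$ we obtain
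$$
\det\bigl(\dots,v_{j-1},v(y),v_{j+1},\dots\bigr)=-\lambda\det\bigl(\dots,v_j,v(y),v_{j+2},\dots\bigr).
$$
Both determinants are nonnegative, so both vanish and $v(y)\in H$. Thus $K(X;Y')=0$. The same argument on the rows then gives $K(X';Y')=0$.

\smallskip
Steps 1 and 2 together show that no minor of order $k$ vanishes.
\end{proof}

\begin{prop}
\label{prop:NoAtom}
A $3$--nonnegative geodesic current has no atoms.
\end{prop}

\begin{proof}
For a separated pair of order $3$, let $m_{ij}=\mu\bigl([x_i,x_{i+1})\times[y_j,y_{j+1})\bigr)$. Rescale the matrix so that its middle row and middle column consist of $1$'s. The nonnegativity of its determinant then reads
$$
(\E^{m_{11}}-1)(\E^{m_{22}}-1)\geq(1-\E^{-m_{12}})(1-\E^{-m_{21}}).
$$
Suppose that $(x_2,y_1)$ is an atom, and let $x_3$ tend to $x_2$ with the other points fixed. Then $m_{22}$ tends to $0$ by Lemma~\ref{lem:Pencils}, while $m_{21}$ is at least the mass of the atom. The numbers $m_{11}$ and $m_{12}$ do not change, and $m_{12}>0$ by Proposition~\ref{prop:Strict} with $k=2$. This is a contradiction.
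\end{proof}

\section{Bounding the rank}
\label{sect:Rank}

Fix $k\geq2$. Throughout this section, $\mu$ is a geodesic current without atoms or the opposite of one, and no minor of order at most $k$ vanishes. The second sign will only be needed in \S\ref{sect:Signs}.

\subsection{A test configuration}
Identify $\bS$ with $\R\cup\{\infty\}$ using the metric $m$. For $g\in\PSL_2(\R)$ and $-4\leq x<y\leq4$, set
$$
K(x,y)=\exp\Bigl(-\mu\bigl(g([-4,x]\times[y,4])\bigr)\Bigr).
$$
This is a kernel for $\mu$ in the coordinate given by $g$, and $K(-4,y)=K(x,4)=1$. For fixed $x$ and $y$, it is a continuous function of $g$ on the compact space $\Gamma\backslash\PSL_2(\R)$.

Fix points $-4=x_1<\dots<x_k\leq-3$. For $j\leq k$, let $X_j=(x_1,\dots,x_j)$ and $Y_j=(-x_j,\dots,-x_1)$. For an integer $N\geq k$, consider the grid $z_i=i/N\in(-1,2)$, where $1-k\leq i\leq N+k-1$. Define
\begin{align*}
A_j(i)&=K(X_j;z_i,\dots,z_{i+j-1}),\\
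B_j(i)&=K(z_{i-j},\dots,z_{i-1};Y_j),\\
C_j(i)&=K(z_{i-j},\dots,z_{i-1};z_i,\dots,z_{i+j-1}),
\end{align*}
and $D_j=K(X_j;Y_j)$. For $1\leq i\leq N$, the Exchange Inequality controls the sign of
$$
R_j(i)=\log\frac{A_j(i)B_j(i)}{C_j(i)D_j}.
$$
We will compare this number with
$$
\beta(i)=\mu\bigl(g([-4,z_{i-1}]\times[z_i,4])\bigr).
$$
In what follows, constants and error terms $O(\ )$ are independent of $g$, $N$ and $i$. The box defining $\beta(i)$ has Liouville mass $\log\bigl(\frac N8(4+z_i)(4-z_{i-1})\bigr)$. Therefore \eqref{eq:Average} gives
\begin{equation}
\label{eq:Beta}
\int_{\Gamma\backslash\PSL_2(\R)}\beta(i)\,dg=s_m(\mu)\log N+O(1).
\end{equation}

\subsection{Factoring the minors}

\begin{lem}
\label{lem:Key}
There are a constant $c$ and positive numbers $a_r(i)$, $b_r(i)$, for $1\leq r\leq k-1$, such that
\begin{equation}
\label{eq:Sums}
\sum_ia_r(i)\leq c,\qquad\sum_ib_r(i)\leq c,
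\end{equation}
and such that, for $1\leq j\leq k$ and $1\leq i\leq N$,
\begin{equation}
\label{eq:Key}
R_j(i)=\sum_{r=1}^{j-1}\ \sum_{l=0}^{j-1-r}\bigl(\log a_r(i+l)+\log b_r(i-l)\bigr)+j\beta(i)+O(1).
\end{equation}
\end{lem}

\begin{proof}
We treat the four factors of $R_j(i)$ in turn. For $1\leq i\leq N+k-1-r$, define
$$
a_r(i)=\left|\frac{A_{r+1}(i)\,A_{r-1}(i+1)}{A_r(i)\,A_r(i+1)}\right|.
$$
Since $A_0=A_1=1$, an induction on $j$ gives
$$
|A_j(i)|=\prod_{r=1}^{j-1}\ \prod_{l=0}^{j-1-r}a_r(i+l).
$$

The $a_r(i)$ are increments of a monotone function. To see this, define
$$
f_r(W)=\frac{K(x_1,\dots,x_{r-1},x_{r+1};W)}{K(X_r;W)}
$$
for an increasing $r$--tuple $W$ in $(-3,3)$. For $w_0<\dots<w_r$, apply \eqref{eq:Jacobi} to the last two rows and the two extreme columns of the matrix defining $K(X_{r+1};w_0,\dots,w_r)$. We find
\begin{multline*}
f_r(w_1,\dots,w_r)-f_r(w_0,\dots,w_{r-1})\\
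=\frac{K(X_{r+1};w_0,\dots,w_r)\,K(X_{r-1};w_1,\dots,w_{r-1})}{K(X_r;w_0,\dots,w_{r-1})\,K(X_r;w_1,\dots,w_r)}.
\end{multline*}
The right hand side always has the sign $\epsilon_{r-1}\epsilon_{r+1}$. Its absolute value is $a_r(i)$ when $w_l=z_{i+l}$.

Enlarge the grid by $k$ fixed points in $(-3,-2)$ and $k$ fixed points in $(2,3)$. Slide a window of $r$ consecutive points from its leftmost position $W^-$ to its rightmost position $W^+$. All increments of $f_r$ have the same sign, so
$$
\sum_ia_r(i)\leq|f_r(W^+)-f_r(W^-)|.
$$
The right hand side does not depend on $N$. It is continuous on $\Gamma\backslash\PSL_2(\R)$, hence bounded.

Replacing $K(x,y)$ by $K(-y,-x)$ transposes the matrices and reverses the order of both rows and columns. This does not change determinants. The same argument therefore gives positive numbers $b_r(i)$ with bounded sum such that $|B_j(i)|=\prod_{r=1}^{j-1}\prod_{l=0}^{j-1-r}b_r(i-l)$.

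By compactness again, $\log|D_j|=O(1)$.

It remains to show that $\log|C_j(i)|=-j\beta(i)+O(1)$. Let $h\in\PSL_2(\R)$ be the map $t\mapsto(i+t)/N$, and consider the compact set
$$
\Omega=\bigl([-k,-1]\times[0,\infty]\bigr)\cup\bigl([-\infty,-1]\times[0,k]\bigr)\subset G(\widetilde S).
$$
The box defining any entry of the determinant $C_j(i)$ differs from the box defining $\beta(i)$ by a subset of $gh\Omega$. Since $\Gamma$ is cocompact, the masses of all translates of $\Omega$ under $\PSL_2(\R)$ are uniformly bounded. Each entry is thus equal to $\E^{-\beta(i)+O(1)}$. By \eqref{eq:Gauge},
$$
C_j(i)=\Delta^\mu\bigl(gh(-j,\dots,-1);\,gh(0,\dots,j-1)\bigr)\,\E^{-j\beta(i)+O(1)}.
$$
The first factor is a continuous and nowhere vanishing function of the class of $gh$ in $\Gamma\backslash\PSL_2(\R)$. Its absolute value is therefore bounded away from $0$ and $\infty$.
\end{proof}

By \eqref{eq:Sums} and the inequality of arithmetic and geometric means, each set $I$ of indices satisfies
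\begin{equation}
\label{eq:AMGM}
\sum_{i\in I}\log a_r(i)\leq|I|\log\frac c{|I|},
\end{equation}
and similarly for $b_r$.

\subsection{The rank inequality}

\begin{prop}[Rank Inequality]
\label{prop:Rank}
If $\mu\in\CC(S)$ is $(k+1)$--nonnegative and has a nonzero minor of order $k\geq2$, then $s_m(\mu)\geq k-1$.
\end{prop}

\begin{proof}
The standing hypotheses of this section hold by Propositions~\ref{prop:Strict} and~\ref{prop:NoAtom}. Lemma~\ref{lem:Exchange}(2) gives $R_k(i)\geq0$. For each $N$, use \eqref{eq:Beta} to choose $g$ such that
$$
\sum_{i=1}^N\beta(i)\leq s_m(\mu)N\log N+O(N).
$$
Now sum \eqref{eq:Key} over $i$, with $j=k$. There are $k(k-1)/2$ pairs $(r,l)$, and by \eqref{eq:AMGM} each contributes at most $-2N\log N+O(N)$. Hence
$$
0\leq\sum_{i=1}^NR_k(i)\leq k\bigl(s_m(\mu)-k+1\bigr)N\log N+O(N).
$$
The result follows by letting $N$ tend to infinity.
\end{proof}

\section{From currents to Hitchin characters}

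\subsection{Reconstructing the homomorphism}

\begin{prop}
\label{prop:Reconstruct}
Let $n\geq2$, and let $\mu\in\CC(S)$ have no atoms. Suppose that all minors of order $n$ are positive and that all minors of order $n+1$ vanish. Then $\mu=\mu_\rho$ for a unique $\rho\in\Hit_n(S)$.
\end{prop}

This is close to the main construction of \cite{Lab2}. The difference is that we control only separated pairs, so the curve must first be built on the universal cover of the circle.

\begin{proof}
Identify the universal cover of $\bS$ with $\R$, with deck transformation $x\mapsto x+1$. Let $\widetilde\Gamma$ be the group of lifts of elements of $\Gamma$. The strip $U=\{(x,y);\,x<y<x+1\}$ is the universal cover of $G(\widetilde S)$.

\smallskip
\noindent\textsc{Step 1.} A kernel on $U$.

Write the lift of $\mu$ as $\mu_1+\mu_2$, where $\mu_1$ is carried by $\{y\leq x+\frac12\}$ and $\mu_2$ by its complement. Set
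$$
\log K(x,y)=-\mu_1\bigl((-\infty,x]\times[y,\infty)\bigr)-\mu_2\bigl([x,\infty)\times(-\infty,y]\bigr).
$$
Both terms are masses of relatively compact subsets of $U$. The function $K$ satisfies \eqref{eq:Kernel}, and is continuous by Lemma~\ref{lem:Pencils}.

\smallskip
\noindent\textsc{Step 2.} There are continuous maps $\eta\colon\R\to(\R^n)^*$ and $\xi\colon\R\to\R^n$, unique up to the action of $\GL_n(\R)$, such that $K(x,y)=\langle\eta(x),\xi(y)\rangle$ on $U$.

On every open rectangle in $U$, the function $K$ has rank exactly $n$. It therefore has such a factorization there, and $\GL_n(\R)$ acts simply transitively on the set of factorizations. Restriction to a smaller rectangle is consequently a bijection, and the germs of factorizations form a covering space of $U$. This covering has a section because $U$ is simply connected. Along a section, the vector $\xi(y)$ attached to $(x,y)$ is locally constant in $x\in(y-1,y)$, so it depends only on $y$. Similarly, $\eta(x)$ depends only on $x$.

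If $y_1<\dots<y_n<y_1+1$, choose $n$ points $x_i$ in $(y_n-1,y_1)$. The corresponding minor is nonzero, so $\det\bigl(\xi(y_1),\dots,\xi(y_n)\bigr)\neq0$. By connectedness, the sign of this determinant is constant. The analogous statements hold for $\eta$.

\smallskip
\noindent\textsc{Step 3.} The action of $\widetilde\Gamma$.

For $\gamma\in\widetilde\Gamma$, the function $K(\gamma x,\gamma y)$ is another kernel for $\mu$. Its quotient by $K(x,y)$ has rank $1$ on rectangles. By the argument of Step~2, this quotient is of the form $u(x)v(y)$ with $u$, $v>0$. Uniqueness in Step~2 then provides $A_\gamma\in\GL_n(\R)$ such that
$$
\xi(\gamma y)=v(y)A_\gamma\xi(y)\qquad\text{and}\qquad\eta(\gamma x)=u(x)\,\eta(x)\circ A_\gamma^{-1}.
$$
The constancy of sign in Step~2 shows that $\det A_\gamma>0$. The curve $[\xi]$ in $\mathbb P(\R^n)$ contains a projective frame, so a projective map is determined by its action on this curve. Thus $\gamma\mapsto[A_\gamma]$ is a homomorphism $\widetilde\Gamma\to\PSL_n(\R)$.

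\smallskip
\noindent\textsc{Step 4.} The curve closes up.

Let $\gamma$ be the lift with fixed points of a nontrivial element of $\Gamma$, and let $a\in\R$ be one of its attracting fixed points. Let $B\neq0$ be a limit of a subsequence of the matrices $A_\gamma^l/\Vert A_\gamma^l\Vert$, as $l\to+\infty$. For $y$ near $a$, the lines $[A_\gamma^l\xi(y)]=[\xi(\gamma^ly)]$ converge to $[\xi(a)]$, so $B\xi(y)\in\R\xi(a)$. These vectors $\xi(y)$ span $\R^n$. The image of $B$ is therefore $\R\xi(a)$.

The same argument applies to the attracting fixed point $a+1$, with the same $B$. Hence $[\xi(a+1)]=[\xi(a)]$. Such points $a$ are dense, so $[\xi]$ has period $1$ and the deck transformation acts trivially on $\mathbb P(\R^n)$. We obtain a homomorphism $\rho\colon\Gamma\to\PSL_n(\R)$ that satisfies the hypothesis of Theorem~\ref{thm:Guichard}. After a change of basis, it is a Hitchin homomorphism.

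The image of $B$ is the attracting line of $\rho(\gamma)$. By Theorem~\ref{thm:Labourie}(1) and density, $[\xi]=\F_\rho^{(1)}$. The dual argument gives $\ker\eta=\F_\rho^{(n-1)}$. It follows that $\mu=\mu_\rho$.

\smallskip
\noindent\textsc{Step 5.} Uniqueness.

Suppose that $\mu=\mu_{\rho'}$ for another Hitchin homomorphism $\rho'$ into $\PSL_n(\R)$. Lift its curves of lines and hyperplanes to continuous maps $\xi'$, $\eta'$ on $\R$, with $\langle\eta',\xi'\rangle>0$ on $U$. As in Step~3, we can rescale them so that they factor $K$. By Step~2, they differ from $\xi$, $\eta$ by an element $A\in\GL_n(\R)$, which conjugates $\rho$ to $\rho'$.

If $n$ is odd, we are done. If $n$ is even, the sign of $\det\bigl(\xi'(y_1),\dots,\xi'(y_n)\bigr)$ does not depend on the choice of the continuous lift $\xi'$. It is constant on the connected set of Hitchin homomorphisms. Hence $\det A>0$, and $\rho=\rho'$ in $\Hit_n(S)$.
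\end{proof}

\subsection{Characterization of the Hitchin components}

\begin{proof}[Proof of Theorem~\ref{thm:Finite}]
The zero current corresponds to $n=1$, so assume $\mu\neq0$. Since $p\geq3$, the current $\mu$ has no atoms. Let $n$ be the largest integer $n\leq p-1$ for which some minor of order $n$ is nonzero. Then $n\geq2$, and all minors of order $n$ are positive by Proposition~\ref{prop:Strict}. Proposition~\ref{prop:Rank} gives
$$
n\leq s_m(\mu)+1<p-1.
$$
By the maximality of $n$, all minors of order $n+1$ vanish. Proposition~\ref{prop:Reconstruct} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We saw that $\rho\mapsto\mu_\rho$ is continuous and takes totally nonnegative values. It reaches every totally nonnegative current by Theorem~\ref{thm:Finite}. It is injective because $\mu_\rho$ determines $n$, and by Proposition~\ref{prop:Reconstruct}.

It remains to prove that the inverse is continuous. The space $\CC(S)$ is metrizable, so it is enough to show that a sequence $\rho_i\in\Hit_{n_i}(S)$ has a convergent subsequence whenever $\mu_{\rho_i}$ converges. The numbers $s_m(\mu_{\rho_i})$ are bounded. By Theorem~\ref{thm:Finite}, we can therefore assume that $n_i=n$ is constant, and that $n\geq2$.

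Let $\gamma\neq1$ have attracting and repelling points $\gamma^+$ and $\gamma^-$, and pick $y\in(\gamma^+,\gamma^-)$. The forms $\eta(\gamma^-)$ and $\eta(\gamma^+)$ are eigenvectors of the transpose of $\rho(\gamma)$, for its eigenvalues $\lambda_1$ and $\lambda_n$ of largest and smallest modulus. By \eqref{eq:Kernel},
$$
\mu_\rho\bigl([\gamma^-,\gamma^+]\times[\gamma y,y]\bigr)=\log|\lambda_1/\lambda_n|.
$$
This is the sum of the length functions $\ell_a^\rho(\gamma)$ of \cite{BD}. The box is compact, so the eigenvalues of $\rho_i(\gamma)$ are bounded for each $\gamma$. A set of characters with this property is relatively compact in the character variety; see for instance \cite{Par}. Since $\Hit_n(S)$ is closed, the proof is complete.
\end{proof}

\section{Totally nonnegative functions on the fundamental group}

\begin{proof}[Proof of Theorem~\ref{thm:Functions}]
Let $\Lambda=\Gamma o$. A function $f$ as in the statement defines an invariant function $K_f(\alpha o,\beta o)=f(\alpha^{-1}\beta)$ on pairs of distinct points of $\Lambda$. For $f_\rho(\gamma)=|\phi(\rho(\gamma)v)|$, this function satisfies \eqref{eq:Kernel} for the current $\mu_\rho$. Multiplication by $\E^\theta$ only rescales rows and columns. The functions listed in the theorem are therefore totally nonnegative.

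Conversely, let $f$ be totally nonnegative. For a box with corners in $\Lambda$, let $b\geq0$ be the logarithm of the left hand side of \eqref{eq:Kernel} for $K_f$. This is an additive and invariant function of the box. Locally, it is the mixed difference of $F(x,y)=b([x_0,x]\times[y_0,y])$, which is nondecreasing in each variable.

The limits of $F$ from the left in both variables form the distribution function of a Lebesgue--Stieltjes measure. The mass of $[x,x')\times[y,y')$ is the limit of $b$ as four points of $\Lambda$ approach $x$, $x'$, $y$, $y'$ from the left. These local measures consequently agree, and define a geodesic current $\mu$. Its minors are limits of rescaled minors of $f$, so $\mu=\mu_\rho$ by Theorem~\ref{thm:Main}.

The value of $b$ on a box lies between the $\mu$--masses of its interior and of its closure. These are equal, since $\mu_\rho$ has no atoms. The invariant function $h=\log(K_f/K_{f_\rho})$ thus has vanishing mixed difference on every box. In other words, for distinct $x$, $x'\in\Lambda$, the function
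$$
\delta_{xx'}(y)=h(x,y)-h(x',y)
$$
is constant on each of the arcs $(x,x')$ and $(x',x)$. Let $c(x,x')$ be its value on the first arc minus its value on the second. Note that $c(x,x')=c(x',x)$.

Let $(x,y,z)$ be a counterclockwise triple. The sum $\delta_{xy}+\delta_{yz}+\delta_{zx}$ vanishes. Comparing its values on the two sides of $y$ gives $c(x,y)=c(y,z)$, and it follows that $c$ is a constant. Evaluating this sum on the arc $(x,y)$ also gives
$$
\delta_{xy}(z)+\delta_{yz}(x)+\delta_{zx}(y)=-c.
$$
The left hand side is the coboundary of the invariant cochain $h(y,x)-h(x,y)$ on $\Lambda\cong\Gamma$. Thus $c$ times the orientation cocycle is a coboundary. The orientation cocycle represents a nonzero multiple of the Euler class of $S$ in $H^2(\Gamma;\R)$, so $c=0$.

Each $\delta_{xx'}$ is therefore a constant. By additivity and invariance, $\delta_{\alpha o,\beta o}=\theta(\beta)-\theta(\alpha)$ for a homomorphism $\theta\colon\Gamma\to\R$. Then $h(\alpha o,\beta o)-\theta(\alpha^{-1}\beta)$ does not depend on $\alpha$, and is constant by invariance. After rescaling $v$, we obtain $f=\E^\theta f_\rho$.
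\end{proof}

\section{Other sign patterns}
\label{sect:Signs}

\begin{proof}[Proof of Theorem~\ref{thm:Signs}]
Set $\sigma_k=\epsilon_{k-1}\epsilon_{k+1}$ for $1\leq k\leq p-1$. These signs determine $\epsilon_2$, \dots, $\epsilon_p$. We will show that $\sigma_{k-1}=-1$ implies $\sigma_k=-1$. The sequence then consists of $q$ signs $+1$, for some $q\geq0$, followed by signs $-1$. By Lemma~\ref{lem:Powers}, this is the sequence of $(q-\frac12)L_m$.

Suppose that $\sigma_{k-1}=-1$ and $\sigma_k=+1$, and use the notation of \S\ref{sect:Rank}. Lemma~\ref{lem:Exchange}(1) gives $R_{k-1}(i)<0<R_k(i)$. For $N>2k$, let $I=\{1,\dots,N\}$ and $I'=\{k+1,\dots,N-k\}$. Then
$$
\Sigma=(k-1)\sum_{i\in I}R_k(i)-k\sum_{i\in I'}R_{k-1}(i)>0.
$$

Expand $\Sigma$ using \eqref{eq:Key}. If $\log a_r(i)$ occurs in the second sum, or if $i\in I'$, it occurs exactly $k-r$ times in the first sum. It occurs at most $k-1-r$ times in the second. Its coefficient in $\Sigma$ is then at least
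$$
(k-1)(k-r)-k(k-1-r)=r.
$$
The other terms $\log a_r(i)$ have nonnegative coefficients, and the same holds for all the $\log b_r(i)$. These coefficients are bounded, and all the logarithms are at most $\log c$. Finally, the terms $\beta(i)$ with $i\in I'$ cancel. Hence
$$
\Sigma\leq\sum_{i\in I'}\log a_1(i)+k(k-1)\sum_{i\in I-I'}\beta(i)+O(N).
$$
The set $I-I'$ has $2k$ elements. By \eqref{eq:Beta}, we can choose $g$ so that the second sum is at most a constant times $\log N$. By \eqref{eq:AMGM}, we obtain $\Sigma\leq-N\log N+O(N)$. This is a contradiction for large $N$.
\end{proof}

\end{document}
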